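\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\co}{\mathcal O}
\newcommand{\Ov}{\breve{\mathcal O}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Ta}{\mathrm{Ta}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Falt}{\mathrm{Falt}}
\newcommand{\dR}{\mathrm{dR}}
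\newcommand{\N}{\mathrm N}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{BigThm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\theBigThm}{\Alph{BigThm}}

\title{A short proof of the averaged Colmez formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a CM field. We give a short proof of the formula, due to Andreatta--Goren--Howard--Madapusi Pera and to Yuan--Zhang, for the average Faltings height of abelian varieties with complex multiplication by $\co_E$.

The proof applies the product formula to the values of a rational function on a unitary Shimura curve. It uses no Borcherds products, N\'eron--Tate heights or holomorphic projection, and it needs no information about the singularities of an integral model.
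\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The average Colmez conjecture}

Fix a CM field $E$ of degree $2d$. Write $F$ for its totally real subfield of degree $d$, and $\chi$ for the quadratic character of $E/F$. An abelian variety with complex multiplication by $\co_E$ and CM type $\Phi$ extends to an abelian scheme $A$ over the integers of some number field $K$. Its Faltings height is
\[
h^\Falt_{(E,\Phi)}=\frac{\widehat{\deg}\,\big(\det \Lie(A)^\vee\big)}{[K:\Q]},
\qquad\text{with metrics}\quad \|s\|^2=\Big|\int_{A(\C)}s\wedge\overline s\,\Big| .
\]
Colmez \cite{Col} showed that this number is determined by $(E,\Phi)$, and conjectured a formula for it in terms of Artin $L$-functions. The conjecture is known for abelian fields by \cite{Col,Ob}, and the first non-abelian cases were obtained by Yang \cite{Ya}. Its average over the $2^d$ CM types is the following statement.

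\begin{BigThm}\label{thm:A}
For every CM field $E$,
\[
\frac1{2^d}\sum_\Phi h^\Falt_{(E,\Phi)}
=-\frac12\cdot\frac{L'(0,\chi)}{L(0,\chi)}-\frac14\cdot\log\left|\frac{D_E}{D_F}\right|-\frac d2\cdot\log(2\pi).
\]
\end{BigThm}

In this formula $D_E$ and $D_F$ are discriminants, and $L(s,\chi)$ has no Gamma factors. The theorem was proved by Andreatta--Goren--Howard--Madapusi Pera \cite{AGHM} and independently by Yuan--Zhang \cite{YZ}. Tsimerman \cite{Ts} deduced from it the Andr\'e--Oort conjecture for Siegel modular varieties. Our purpose is to give a simpler proof.

For $d=1$, Theorem \ref{thm:A} is the classical Chowla--Selberg formula \cite{CS}, in the form given to it by Deligne \cite{Del}. We therefore assume throughout that $d\ge2$.

\subsection{Nearby CM types}

To a CM type $\Phi$ and an embedding $\sigma$ of $E$ we attach in \S\ref{ss:eigenlines} a real number $h(\Phi,\sigma)$, the normalized height of the $\sigma$-eigenline in the de Rham homology of $A$. A discriminant calculation reduces Theorem \ref{thm:A} to the following statement.

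\begin{BigThm}\label{thm:B}
Let $\Phi_1$ be a CM type containing $\iota$, and let $\Phi_0$ be obtained from it by replacing $\iota$ with $\overline\iota$. Then
\[
h(\Phi_1,\iota)-h(\Phi_0,\iota)=\frac1d\cdot\frac{L'(0,\chi)}{L(0,\chi)} .
\]
\end{BigThm}

\subsection{From the product formula to Colmez's conjecture}

Let $A_0$ and $A_1$ have types $\Phi_0$ and $\Phi_1$. Their product is a point $P$ on a unitary Shimura curve $X$, and the left side of Theorem \ref{thm:B} is essentially the height of the tangent line at $P$. The curve carries special divisors $Z(\alpha)$, indexed by $\alpha\in F^\times$, which parametrize homomorphisms of norm $\alpha$ out of $A_0$. The divisor $Z(\alpha)$ passes through $P$ once for each $a\in\co_E$ with $a\overline a=\alpha$.

Some nonzero polynomial in a Hecke operator kills the Picard group of $X$. Applying its square to $P$ gives a rational function $f$ that vanishes at $P$, and whose zeros and poles are all isogenous to $P$. We evaluate $f$ on $Z(\alpha)$, using its leading coefficient at $P$, and apply the product formula to the resulting number.

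At each place, a local reciprocity law expresses $\log|f(Z(\alpha))|$ as an explicit sum over lattice vectors, up to the $\alpha$-th coefficient of a modular form of weight two. These forms never have to be identified. After averaging over a genus, the explicit sums add up to the coefficients of another form of weight two, built from theta series and the derivative of an Eisenstein series. The one discrepancy is that the height of the tangent line appears where $L'(0,\chi)/L(0,\chi)$ should be. As a result, the difference of the two sides of Theorem \ref{thm:B}, multiplied by a nonzero theta series of weight one, is modular of weight two. So the difference is zero.

It is enough to use those $\alpha$ that are units at the bad primes. For these $\alpha$ the integral model of $Z(\alpha)$ is \'etale at the bad primes, whatever the model of $X$ looks like. The reciprocity law there comes from compactness and a first order calculation near each zero or pole of $f$.

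\begin{remark}
The closest earlier proof is that of Yuan--Zhang. The reduction to nearby CM types, the use of the Kodaira--Spencer map of a Shimura curve, and the final separation of modular forms by weight all come from \cite{YZ}, where Theorem \ref{thm:B} is also proved in a different normalization. The product of a theta series with the derivative of an Eisenstein series goes back to Gross--Zagier \cite{GZ}, and absorbing local errors into theta series goes back to \cite{YZZ}. Versions of this method for unitary groups are developed by Qiu \cite{Qiu} and Guo \cite{Guo}.

What is new here is the use of a principal CM divisor, and the treatment of the bad primes. They replace the modularity of the generating series of Hecke correspondences, the N\'eron--Tate pairing, the holomorphic projection, and the integral models of quaternionic curves used in \cite{YZ}. We also have no need of the orthogonal Shimura varieties, Borcherds products, Breuil--Kisin modules and $2$-adic Whittaker calculations of \cite{AGHM}, or of the Green function formula of \cite{BKY}. No result of \cite{AGHM}, \cite{YZ} or \cite{Col} is used.
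\end{remark}

\begin{remark}
Several other ingredients are borrowed, although we prove what we need of them. The divisors $Z(\alpha)$ are those of Kudla--Rapoport \cite{KR}. The Green function and the incoherent Eisenstein series are Kudla's \cite{Ku}, and the curvature of the Green function is the form of Kudla--Millson \cite{KM}. The calculation at good primes follows \cite{Gr,KRY1,How}, and our description of Hodge filtrations by ideals is that of Howard \cite{How}; compare also \cite{RSZ}. The use of leading coefficients is a form of the adjunction formula of \cite{BHY}. Proposition \ref{prop:valuation} is in substance a case of Colmez's calculation of $p$-adic periods. Finding theta series in the vertical and archimedean parts of an arithmetic generating series is a method of \cite{KRY2}, and comparing only the coefficients prime to the bad places is a device found in \cite{Zh}.
\end{remark}

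\subsection{Prerequisites and conventions}

We use the basic theory of abelian varieties and of complex multiplication, including the Shimura--Taniyama formula and Tate's isogeny theorem \cite{Ta1,Ta2}. We use the deformation theory of Serre--Tate and Grothendieck--Messing \cite{Me}, and the relation of crystalline to de Rham cohomology \cite{BO}. On the analytic side we use the functional equation of $L(s,\chi)$, the nonvanishing of $L(1,\chi)$, and the transformation law of theta series \cite{We}.

The number field $K\subset\C$ contains all conjugates of $E$, and is enlarged whenever convenient. Put $\Sigma=\Hom(E,K)$. For a metrized line bundle on $\Spec(\co_K)$ put $h=\widehat{\deg}/[K:\Q]$. Homomorphisms between objects with $\co_E$-action are $\co_E$-linear. We let $\co_E$ act on duals through complex conjugation, and polarizations are required to be $\co_E$-linear. We write $\Ta$ for the full Tate module, $\fd$ for a different, $\N$ for the absolute norm, and $\widehat E$ for the finite adeles of $E$.

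\section{Abelian varieties with complex multiplication}

In this section we define the heights $h(\Phi,\sigma)$, and study homomorphisms between the reductions of two abelian varieties with nearby CM types.

\subsection{De Rham homology}\label{ss:derham}

Let $A$ be an abelian scheme with $\co_E$-action over an $\co_K$-algebra $R$. Write $H(A)$ for its first de Rham homology, and $\Fil(A)$ for the kernel of $H(A)\to\Lie(A)$. The module $H(A)$ is locally free over $\co_E\otimes R$. Indeed, this can be checked at geometric points, where it follows from the freeness of Betti or crystalline homology; compare \cite[Lemme 1.3]{Ra}. We use the same notation for direct factors of $A[p^\infty]$.

For $I\subset\Sigma$ and $\sigma\in\Sigma$ put
\[
J_I=\ker\Big(\co_E\otimes\co_K\to\prod_{\sigma\in I}\co_K\Big),\qquad H(A)_\sigma=H(A)/J_{\{\sigma\}}H(A).
\]
In characteristic zero $H(A)_\sigma$ is the $\sigma$-eigenspace.

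Given a finite place $v\mid p$ of $K$, let $\Ov$ be the completed strict henselization of $\co_K$ at $v$, and let $k$ be its residue field. For a ring homomorphism $i:\co_E\to k$, let $\Sigma_i$ be the set of $\sigma$ that reduce to $i$, and let $\pi\in\co_E$ be a uniformizer at the prime $\ker(i)$. Then
\begin{equation}\label{eq:monogenic}
\co_E\otimes\Ov=\prod_i\ \Ov[T]\Big/\prod_{\sigma\in\Sigma_i}(T-\sigma\pi),\qquad T=\pi\otimes1,
\end{equation}
and on the $i$-th factor $J_I$ is generated by $\prod_{\sigma\in I\cap\Sigma_i}(T-\sigma\pi)$. Hence $J_{I\sqcup I'}=J_IJ_{I'}$, and the annihilator of $J_I$ is $J_{\Sigma\smallsetminus I}$, also after any base change.

If $\Phi$ is a CM type, say that a $p$-divisible group $G$ as above has \emph{type $\Phi$} if $\Fil(G)=J_\Phi H(G)$. Its dual then has type $\Phi$ too. An abelian scheme over $\co_K$ with CM type $\Phi$ satisfies this condition, since both sides are direct summands and they agree over $K$.

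\begin{lemma}\label{lem:rigid}
Let $R'\to R$ be a surjection of Artinian local $\co_K$-algebras of residue characteristic $p$. A group of type $\Phi$ over $R$ has a unique lift of type $\Phi$ to $R'$, and every homomorphism between two such groups lifts uniquely.
\end{lemma}

\begin{proof}
We may assume that the kernel has square zero. Let $H'$ be the value of the Dieudonn\'e crystal on $R'$. By Grothendieck--Messing theory, lifts of the group correspond to lifts of the Hodge filtration to $H'$, and a homomorphism lifts exactly when it respects the lifted filtrations. The only permitted lift is $J_\Phi H'$, and every $\co_E$-linear map respects it.
\end{proof}

\subsection{Heights of eigenlines}\label{ss:eigenlines}

Let $A/\co_K$ have CM by $\co_E$ of type $\Phi$, and let $\lambda$ be a polarization. Its kernel is $A[\fs]$ for an ideal $\fs=\overline\fs$ of $\co_E$. It defines a pairing $\psi_\dR$ on $H(A)$ and, for each $K\to\C$, an integral Riemann form $\psi_B$. These are related by $\psi_\dR=\pm2\pi i\,\psi_B$. Metrize the line bundle $H(A)_\sigma$ by $\|b\|^2=|\psi_B(b,\overline b)|$, and put
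\[
h(\Phi,\sigma)=h\big(H(A)_\sigma\big)+\frac1{4d}\log\N\fs .
\]

\begin{lemma}\label{lem:eigenline}
The number $h(\Phi,\sigma)$ does not depend on $(A,\lambda)$, and
\begin{equation}\label{eq:conjugate}
h(\Phi,\sigma)+h(\Phi,\overline\sigma)=\log(2\pi)+\frac1{2d}\log|D_E| .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying $\lambda$ by a totally positive $a\in\co_F$ lowers the first term of the definition by $\frac1{2d}\log\N_{F/\Q}(a)$, and raises the second by the same amount. An isogeny $A'\to A$ with kernel $A'[\mathfrak a]$ maps $H(A')$ onto $\mathfrak aH(A)$, because on each $p$-divisible group it is an isomorphism times a local generator of $\mathfrak a$. Pulling back $\lambda$ replaces $\fs$ by $\mathfrak a\overline{\mathfrak a}\fs$, so the two terms again change by opposite amounts. Any two pairs $(A,\lambda)$ of type $\Phi$ are related by these operations.

For the same reason $\lambda H(A)=\fs H(A^\vee)$. In a local basis of $H(A)$ we therefore have $\psi_\dR(b,b')=\mathrm{Tr}(\zeta b\overline{b'})$, where $\zeta$ generates $\fs\fd_E^{-1}\otimes\co_K$. Thus $\psi_\dR$ induces an isomorphism
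\begin{equation}\label{eq:pairing}
H(A)_\sigma\otimes H(A)_{\overline\sigma}\simeq\sigma(\fs\fd_E^{-1})\,\co_K .
\end{equation}
It carries the metric to $|\cdot|/2\pi$, and \eqref{eq:conjugate} follows.
\end{proof}

\subsection{Nearby hermitian spaces}\label{ss:nearby}

From now on we fix CM types
\[
\Phi_0=\Upsilon\sqcup\{\overline\iota\},\qquad\Phi_1=\Upsilon\sqcup\{\iota\},
\]
and use $\iota$ to regard $E$ as a subfield of $K$. The letter $v$ denotes a place of $K$, and $w$ the place of $F$ below it. Let $|\cdot|_v$ extend the normalized absolute value of $F_w$, and put $\mu_v=[K_v:F_w]/[K:F]$. Then $\sum_{v\mid w}\mu_v=1$, and the product formula reads $\sum_v\mu_v\log|\cdot|_v=0$.

Choose $(A_0,\lambda_0)$ and $(A_1,\lambda_1)$ of types $\Phi_0$ and $\Phi_1$ so that $\fs_0$ divides $\fs_1$, and $\fs_1$ has no prime factor that is split over $F$. This is possible. The Riemann form $\mathrm{Tr}(\zeta b\overline{b'})$ on $\C^\Phi/\mathfrak a$ has $\fs=\zeta\fd_E\mathfrak a\overline{\mathfrak a}$, and we can choose $\mathfrak a$ to remove the split primes and to make $\fs$ as divisible as we like at the others.

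For a homomorphism $x$ from $A_0$ to a polarized $(A,\lambda)$, or between their homology groups, put $x^\dagger=\lambda_0^{-1}x^\vee\lambda$ and $Q(x)=x^\dagger x$. This is a hermitian form. Let
\[
M=\Hom(\Ta A_0,\Ta A_1),\qquad\widehat W=M\otimes\Q .
\]
The values of $Q$ on $M$ generate an ideal $\fn\subset\co_F$ with $\fn\co_E=\fs_1\fs_0^{-1}$. Let
\[
\cL=\Hom\big(H(A_0)_\iota,H(A_1)_\iota\big),
\]
with its norms $\|\cdot\|_v$ at all places, and fix a basis $\ee$ of $\cL_K$. By definition,
\begin{equation}\label{eq:height L}
-\sum_v\mu_v\log\|\ee\|_v^2=2d\cdot h(\cL)=2d\big(h(\Phi_1,\iota)-h(\Phi_0,\iota)\big)-\log\N\fn .
\end{equation}

To each place $v$ attach the hermitian space
\[
W_v=\begin{cases}
\Hom\big(H_1(A_0(K_v),\Q),H_1(A_1(K_v),\Q)\big)&\text{if $v$ is archimedean,}\\
\Hom(A_{0,k},A_{1,k})\otimes\Q&\text{if $v$ is finite.}
\end{cases}
\]
An element $x\in W_v$ has a realization in $\widehat W_{\fp'}$ for every prime $\fp'\ne w$ of $F$. This needs comment only when $\fp'$ and $v$ have the same residue characteristic. In that case both groups $A_j[\fp'^\infty]$ over $\Ov$ have type $\Phi_0$, so $x$ lifts by Lemma \ref{lem:rigid}, and we take the Tate module of the lift. The realizations preserve $Q$ and detect integrality at $\fp'$. We write $x^\flat\in\widehat W$ for the element that has these components away from $w$, and has component $0$ at $w$ if $w$ is finite.

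For $\beta\in F^\times$, let $\Diff(\beta)$ consist of the real places where $\beta$ is negative and the primes $\fp$ where $\widehat W_\fp$ does not represent $\beta$.

\begin{proposition}\label{prop:nearby}
The set $\Diff(\beta)$ has odd cardinality. If $w$ splits in $E$ then $W_v=0$. Otherwise $W_v$ is a hermitian line, and it represents $\beta$ if and only if $\Diff(\beta)=\{w\}$.
\end{proposition}

\begin{proof}
If $v$ is archimedean, $W_v$ is a line with finite part $\widehat W$. The Riemann relations show that it is negative at $w$ and positive at the other real places. The product formula for $\chi$ now gives the parity of $\Diff(\beta)$.

Let $v$ be finite, and consider the Frobenius elements of $A_0$ and $A_1$ in $E$. By the Shimura--Taniyama formula, their valuations at a prime $\mathfrak P\mid p$ of $E$ are proportional to the number of elements of $\Phi_0$, respectively $\Phi_1$, that induce $\mathfrak P$. If $w$ splits, these numbers differ for $\mathfrak P\mid w$, so $W_v=0$. Otherwise they agree for all $\mathfrak P$. The two Frobenius elements then differ by a root of unity, and $W_v$ is a line by Tate's theorem. It is totally positive and agrees with $\widehat W$ away from $w$, so by parity it differs from $\widehat W$ at $w$. The last assertion is the Hasse principle.
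\end{proof}

\subsection{The size of the obstruction}

Each $x\in W_v$ has a de Rham realization over $\C$ or $\Ov[1/p]$, with components $x_\sigma:H(A_0)_\sigma\to H(A_1)_\sigma$. For finite $v$ it is defined as follows. Crystalline homology for the divided power thickening $\Ov\to\Ov/p$ is a functor on abelian schemes over $\Ov/p$, and it equals the de Rham homology of any lift. We apply it to the unique quasi-homomorphism over $\Ov/p$ that lifts $x$.

The component $x_\iota$ is a multiple of $\ee$, and it measures the failure of $x$ to respect the Hodge filtrations. For archimedean $v$ the definition of the metrics gives $\|x_\iota\|_v^2=|Q(x)|_w$. To state the analogue at a prime $\fp$ of $F$, put
\[
\nu_\fp(\beta)=\ord_\fp(\beta\fn^{-1})+\begin{cases}1&\text{if $\fp$ is unramified in $E$,}\\0&\text{if $\fp$ is ramified in $E$.}\end{cases}
\]

\begin{proposition}\label{prop:valuation}
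Suppose that $w=\fp$ is a nonsplit prime, and that $x\in W_v\otimes_FF_\fp$ is nonzero. Then
\[
-\log\|x_\iota\|_v^2=\nu_\fp(Q(x))\cdot\log\N\fp .
\]
If $\fp$ is inert, then $x$ is integral if and only if $\nu_\fp(Q(x))>0$.
\end{proposition}

\begin{proof}
By linearity we may take $x\in W_v$. Let $A$ be one of $A_0,A_1$, and let $\Phi$ be its type. Let $B$ be either $A\otimes\Ov/p$ or the constant abelian scheme $A_k\otimes_k\Ov/p$. We use the notation of \eqref{eq:monogenic}, and write $i^p$ for the map $a\mapsto i(a)^p$. We claim that for $n\ge1$ and $\sigma'\in\Sigma_{i^{p^n}}$, the Frobenius morphism $B^{(p^{n-1})}\to B^{(p^n)}$ has norm
\begin{equation}\label{eq:frobenius}
|\sigma'\pi|_v^{\,\#(\Phi\cap\Sigma_i)}
\end{equation}
on the $\sigma'$-lines of crystalline homology.

Modulo $p$, the image of Frobenius is $\Fil(B^{(p^n)})$. On the relevant factor this is generated by $\prod_{\sigma\in\Phi\cap\Sigma_i}(T-(\sigma\pi)^{p^n})$ in the first case, and by $T^{\#(\Phi\cap\Sigma_i)}$ in the second. Setting $T=\sigma'\pi$ shows that \eqref{eq:frobenius} is the maximum of the norm and $|p|_v$. The norm is at least $|p|_v$ because Frobenius divides $p$. This proves the claim.

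For large $n$ the $p^n$-th power map of $\Ov/p$ factors through $k$, so the two choices of $B$ have the same $B^{(p^n)}$. The quasi-isogeny between them that lifts the identity of $A_k$ is the ratio of their $n$-fold Frobenius morphisms. By the claim, it is an isometry on every eigenline. We may therefore compute $\|x_\sigma\|_v$ on the Dieudonn\'e modules of $A_{0,k}$ and $A_{1,k}$.

Consider the $i$ whose kernel lies above $\fp$. They form one orbit under $i\mapsto i^p$. The $i$-th components of the two Dieudonn\'e modules are free of rank one over a discrete valuation ring with uniformizer $\pi$. Let $a(i)$ be the valuation of $x$ on this component, so that $\|x_\sigma\|_v=|\pi|_v^{a(i)}$ for $\sigma\in\Sigma_i$. As $x$ commutes with Frobenius, \eqref{eq:frobenius} gives
\[
a(i^p)-a(i)=\#(\Phi_0\cap\Sigma_i)-\#(\Phi_1\cap\Sigma_i).
\]
If $\fp$ is ramified then $\iota$ and $\overline\iota$ lie in the same $\Sigma_i$, so $a$ is constant and $\|x_\iota\|_v=\|x_{\overline\iota}\|_v$. If $\fp$ is inert then $a$ falls by one after the class of $\iota$, rises by one after the class of $\overline\iota$, and is otherwise unchanged. In this case $\|x_\iota\|_v=\N\fp^{-1}\|x_{\overline\iota}\|_v$.

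Finally, $x^\vee\lambda_1x=\lambda_0Q(x)$ and \eqref{eq:pairing} give $\|x_\iota\|_v\|x_{\overline\iota}\|_v=|Q(x)\fn^{-1}|_\fp$. This proves the formula. In the inert case it also shows that the minimum of $a$ is $\frac12\nu_\fp(Q(x))-1$, which gives the last assertion.
\end{proof}

\section{An incoherent Eisenstein series}

This section contains the analytic input, Proposition \ref{prop:eisenstein}. We avoid calculating Whittaker functions at ramified primes by prescribing them in advance.

\subsection{Modular forms}

Let $\tau=(\tau_w)$ be a point in the product of upper half planes indexed by the real places of $F$. Put $y_w=\mathrm{Im}(\tau_w)$, $\N y=\prod y_w$ and $q^\alpha=e^{2\pi i\,\mathrm{Tr}(\alpha\tau)}$. A smooth function $\sum_{\alpha\in F}c(\alpha,y)q^\alpha$ is \emph{modular of weight $n$} if it transforms with parallel weight $n$ under some congruence subgroup of $\mathrm{SL}_2(F)$. No holomorphy or growth condition is imposed. We use three facts.

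\begin{enumerate}
\item[(M1)] A nonzero function is modular of at most one weight.
\item[(M2)] Multiplying $c(\alpha,y)$ by a locally constant function of $\alpha\in\A_{F,f}$ preserves modularity and weight. Indeed, the coefficients are supported on a fractional ideal, so the result is a finite linear combination of translates $\tau\mapsto\tau+b$ with $b\in F$.
\item[(M3)] If $V$ is a totally positive hermitian space of dimension $n$, and $\varphi$ is a Schwartz function on $V\otimes_E\widehat E$, then $\sum_{x\in V}\varphi(x)q^{Q(x)}$ is modular of weight $n$.
\end{enumerate}

\subsection{A $q$-expansion of weight one}

For a nonsplit place $w$ and $\beta\in F_w^\times$, put
\[
g_w(\beta)=\begin{cases}
\Gamma(0,4\pi y_w|\beta|_w)&\text{if $w$ is real,}\\
\max\{0,\nu_\fp(\beta)\}\cdot\log\N\fp&\text{if $w=\fp$ is finite.}
\end{cases}
\]
Here $\Gamma(0,t)=\int_t^\infty e^{-u}\,du/u$. It equals $-\log(e^\gamma t)+O(t)$ as $t\to0$, where $\gamma$ is Euler's constant.

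Let $E^1\subset\widehat E^1$ be the groups of elements of norm one, and give the compact group $[E^1]=E^1\backslash\widehat E^1$ volume one. For a Schwartz function $\varphi$ on $\widehat W$ define
\begin{align*}
\mathcal E(\varphi)={}&\varphi(0)\Big(2\frac{L'(0,\chi)}{L(0,\chi)}-\log\N\fn-\sum_{w\mid\infty}\log(4\pi e^\gamma y_w)\Big)\\
&+\sum_v\mu_v\int_{[E^1]}\ \sum_{0\ne x\in W_v}\varphi(t^{-1}x^\flat)\,g_w(Q(x))\,q^{Q(x)}\,dt .
\end{align*}

\begin{proposition}\label{prop:eisenstein}
Let $\fl$ be an inert prime. Suppose that $\varphi$ is the product of the characteristic function of $M$ away from $\fl$ and an arbitrary Schwartz function $\varphi_\fl$ on $\widehat W_\fl$. Then $\mathcal E(\varphi)$ is modular of weight one.
\end{proposition}

\begin{proof}
The first four steps treat $\varphi=1_M$. They apply to any $\widehat\co_E$-lattice $M\subset\widehat W$, with $\fn$ the ideal generated by its norms.

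\emph{Step 1: the coefficients of $\mathcal E(1_M)$.} Normalize the Haar measure on $\widehat E^1$ so that its maximal compact subgroup has volume one, and let $\mathrm m$ be the covolume of $E^1$. For nonzero $\beta\in\fn$ put $\varrho(\beta)=\prod_{\fp\text{ split}}\nu_\fp(\beta)$. The group $E^1$ acts simply transitively on the vectors of norm $\beta$ in a hermitian line. Unfolding the integral and using Proposition \ref{prop:nearby}, we find that the coefficient of $q^\beta$ for $\beta\neq0$ is
\begin{equation}\label{eq:orbital}
\mathrm m^{-1}\varrho(\beta)\,g_w(\beta)
\end{equation}
if $\beta\in\fn$ and $\Diff(\beta)=\{w\}$, and is zero otherwise.

\emph{Step 2: local functions.} Let $\psi$ be the standard character of $\A_F/F$, and write $\widehat\phi(\beta)=\int\phi(b)\psi(-\beta b)\,db$ for the local Fourier transforms with self-dual measures. Fix a prime $\fp$, and let $m$ and $c$ be the exponents of $\fp$ in $\fd_F$ and in the conductor of $\chi$. For $\mathrm{Re}(s)>0$ put
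\[
\rho(s)=\int_{F_\fp}\chi(b)|b|^{-s-1}\big(\psi(-b)-1\big)\,db .
\]
If $c>0$, only the shell $\ord_\fp(b)=-m-c$ contributes, and $\rho(s)$ is a nonzero Gauss sum times $\N\fp^{-(m+c)s}$. If $c=0$, summing over shells gives
\[
\rho(s)=-\mathrm{vol}(\co_{F,\fp})\cdot\big(\chi(\fp)\N\fp^{-s}\big)^{m+1}\cdot\frac{L_\fp(s,\chi)}{L_\fp(s+1,\chi)} .
\]

Let $\mathfrak b=(\fn\fd_F)^{-1}\co_{F,\fp}$. Define a function $\phi_\fp$ on $F_\fp/\mathfrak b$ whose value on each nonzero coset is the mean of $\chi(b)|b|^{-s-1}$ over that coset. Whatever value we give it on $\mathfrak b$, its transform is supported on $\fn_\fp$, and
\[
\widehat\phi_\fp(\beta)-\widehat\phi_\fp(0)=\chi(\beta)|\beta|^s\rho(s)\qquad(0\ne\beta\in\fn_\fp).
\]
Put $\eta_\fp(\beta)=1$ if $\fp$ is nonsplit and $\widehat W_\fp$ represents $\beta$, and $\eta_\fp(\beta)=-1$ in all other cases. Then $\eta_\fp=\pm\chi_\fp$. So we can choose the value on $\mathfrak b$ in such a way that the ratio $\omega_\fp(\beta,s)=\widehat\phi_\fp(\beta)/\widehat\phi_\fp(0)$ is
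\[
\omega_\fp(\beta,s)=1+\eta_\fp(\beta)\,\N\fp^{-s\nu_\fp(\beta)}\qquad(0\ne\beta\in\fn_\fp).
\]
By the formulas for $\rho$, this choice makes
\begin{equation}\label{eq:local constant}
\widehat\phi_\fp(0)=\kappa_\fp\cdot\N\fp^{-(m+c+\ord_\fp\fn)s}\cdot\frac{L_\fp(s,\chi)}{L_\fp(s+1,\chi)},
\end{equation}
where $\kappa_\fp$ is the sign $\eta_\fp/\chi_\fp$ times a nonzero constant that depends only on $\chi$ and $\psi$. For almost all $\fp$ we have $\kappa_\fp=1$, and the chosen value is $1$.

At a real place put $\phi_w(b)=y_w^{s/2}(\tau_w+b)^{-1}|\tau_w+b|^{-s}$. With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, the beta integral gives
\[
\widehat\phi_w(0)=-i\,y_w^{-s/2}\,\Gamma_\R(s+1)/\Gamma_\R(s+2).
\]
Define $\omega_w$ by $\widehat\phi_w(\beta)=\widehat\phi_w(0)\,\omega_w(\beta,s)\,e^{2\pi i\beta\tau_w}$. The residue theorem shows that $\omega_w(\beta,0)$ is $2$ for $\beta>0$ and $0$ for $\beta<0$. In the second case, moving the contour up around the branch cut that starts at $b=-\overline\tau_w$ gives $\omega_w'(\beta,0)=\Gamma(0,4\pi y_w|\beta|)$.

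In summary, at every nonsplit place $w$, and for nonzero $\beta\in\fn$,
\begin{equation}\label{eq:omega}
\omega_w(\beta,s)=\begin{cases}2+O(s)&\text{if }w\notin\Diff(\beta),\\ g_w(\beta)\,s+O(s^2)&\text{if }w\in\Diff(\beta).\end{cases}
\end{equation}

\emph{Step 3: the Eisenstein series.} For $\mathrm{Re}(s)>1$ put
\[
\Eis(\tau,s)=\N y^{s/2}+\sum_{b\in F}\prod_w\phi_w(b).
\]
The function $(a,b)\mapsto\chi(a)|a|^{-s-1}\phi_\fp(b/a)$ extends to a locally constant homogeneous function on $F_\fp^2\smallsetminus\{0\}$, with value $1$ at $(0,1)$. It is fixed by an open subgroup of $\mathrm{SL}_2(F_\fp)$ independent of $s$, and by $\mathrm{SL}_2(\co_{F,\fp})$ for almost all $\fp$. Thus $\Eis$ is an Eisenstein series, written as a sum over $\mathbb P^1(F)$, and it is modular of weight one.

The completed $L$-function $\xi(s)=|D_E/D_F|^{s/2}\Gamma_\R(s+1)^dL(s,\chi)$ satisfies $\xi(s+1)=\xi(-s)$. By Poisson summation and \eqref{eq:local constant}, there is a constant $\kappa$ such that
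\[
\Eis(\tau,s)=\N y^{s/2}+\kappa\,C(s)\,\N y^{-s/2}\Big(1+\frac1{L(s,\chi)}\sum_{0\ne\beta\in\fn}\omega(\beta,s)\,q^\beta\Big),
\]
where
\begin{align*}
C(s)&=\big(|D_E/D_F|\cdot\N\fn\big)^{-s}\,\xi(s)/\xi(-s),\\
\omega(\beta,s)&=\prod_{w\mid\infty}\omega_w(\beta,s)\cdot\prod_\fp L_\fp(s,\chi)\,\omega_\fp(\beta,s).
\end{align*}
Almost all factors in the last product are $1$. The finite part grows polynomially in $\beta$, and the archimedean Fourier transforms decay exponentially. So the expansion continues $\Eis$ holomorphically to a neighborhood of the half line $s\ge0$, where it remains modular.

Since $\Diff(\beta)$ is never empty, $\Eis(\tau,0)$ is the constant $1+\kappa$. By (M1), $\kappa=-1$. The constant term of $-\Eis'(\tau,0)$ is therefore $C'(0)-\log\N y$. This is the constant term of $\mathcal E(1_M)$, because $2\Gamma_\R'(1)/\Gamma_\R(1)=-\log(4\pi e^\gamma)$.

Let $r$ be the number of primes ramified in $E/F$. At $s=0$ the factor $L_\fp$ is $1/2$ at inert primes and $1$ at ramified primes, while $L_\fp\omega_\fp=\nu_\fp(\beta)$ at split primes. By \eqref{eq:omega}, the other coefficients of $-\Eis'(\tau,0)$ are given by \eqref{eq:orbital}, with $\mathrm m^{-1}$ replaced by $2^{d+r-1}/L(0,\chi)$.

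\emph{Step 4: the mass formula.} The equality $\mathrm m^{-1}=2^{d+r-1}/L(0,\chi)$ is classical, and it also follows from Step 3. Replace $\widehat W$ by the finite part of a totally positive line that differs from it at one prime, and choose any lattice. One sign $\eta_\fp$ changes, so now $\kappa=1$. Then $\frac12\Eis(\tau,0)$ and the $[E^1]$-average of the theta series of the lattice are
\[
1+\frac{2^{d+r-1}}{L(0,\chi)}\sum\varrho(\beta)q^\beta\qquad\text{and}\qquad1+\mathrm m^{-1}\sum\varrho(\beta)q^\beta,
\]
both summed over the nonzero $\beta\in\fn$ that the line represents. If the two factors were different, a nonzero constant would be modular of weight one. We conclude that $\mathcal E(1_M)=-\Eis'(\tau,0)$ is modular.

\emph{Step 5: general $\varphi_\fl$.} By linearity we may assume that $\varphi_\fl(0)=0$, and by averaging that $\varphi_\fl$ is invariant under $E_\fl^1$. Then $\varphi_\fl=\theta\circ Q$, where $\theta$ is a Schwartz function on $F_\fl$ supported on the nonzero values of $Q$. Enlarge $M$ at $\fl$ to a lattice $M'$ that contains the support of $\varphi$. Then $\mathcal E(\varphi)$ is obtained from $\mathcal E(1_{M'})$ by multiplying the coefficient of $q^\beta$ by $\theta(\beta)$, and (M2) applies.
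\end{proof}

\section{A unitary Shimura curve}

In this section we define the curve and its special divisors, and construct the rational function $f$.

Fix an inert prime $\fl\nmid2D_E\fs_1$ of $F$. Let $S$ consist of $\fl$ and the \emph{nonsplit} primes of $F$ that are not prime to $2D_E\fs_1$. A finite place $v$ is \emph{bad} if $w\in S$, and \emph{good} otherwise. An element $\alpha\in F$ is \emph{admissible} if it is a unit at every prime of $S$.

\subsection{The integral model and its special divisors}

Put $\Upsilon'=\Upsilon\sqcup\{\iota,\overline\iota\}$. Let $\cX$ be the stack over $\co_K$ of polarized abelian schemes $(A,\lambda)$ of dimension $2d$ with $\co_E$-action, such that
\begin{enumerate}
\item[(a)] $A[\fs_0]\subset\ker(\lambda)\subset A[\fs_1]$;
\item[(b)] $J_{\Upsilon'}H(A)\subset\Fil(A)\subset J_\Upsilon H(A)$, and each $a\in\co_E$ acts on the rank two bundle $J_\Upsilon H(A)/\Fil(A)$ with characteristic polynomial $(T-\iota a)(T-\overline\iota a)$.
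\end{enumerate}
The conditions are closed and the degree of $\lambda$ is bounded, so $\cX$ is a separated Deligne--Mumford stack of finite type. It contains the point $P=A_0\times A_1$.

For $\alpha\in F^\times$ let $\cZ(\alpha)$ be the stack of pairs $(A,x)$, where $A$ is a point of $\cX$ and $x:A_0\to A$ satisfies $Q(x)=\alpha$. It is finite and unramified over $\cX$, and is empty unless $\alpha$ is totally positive. Write $X$ and $Z(\alpha)$ for the generic fibers.

\begin{proposition}\label{prop:deform}
Let $v$ be a finite place above the prime $\fp$ of $F$.
\begin{enumerate}
\item Suppose that $v$ is good. Over $\cX_{\Ov}$ there is a line subbundle $\cF\subset H(A)_\iota$, equal to $\Fil(A)_\iota$ in characteristic zero, with the following properties. Lifts of a point $A$ along a square zero extension of Artinian rings correspond to lifts of $\cF$. A homomorphism $x:A_0\to A$ lifts if and only if its crystalline realization maps $H(A_0)_\iota$ into the lifted line.
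\item Suppose that $v$ is bad and $\alpha$ is admissible. Then $\cZ(\alpha)_{\Ov}$ is \'etale over $\Ov$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Serre--Tate theorem we may deform the groups $A[\fp'^\infty]$, for $\fp'\mid p$, one at a time. For $\fp'\ne\fp$, condition (b) says that this group has type $\Phi_0$. By Lemma \ref{lem:rigid} it lifts uniquely, together with $\lambda$ and $x$. Condition (a) persists, since it says that certain multiples of $\lambda$ and $\lambda^{-1}$ by elements of $E$ are homomorphisms. So only $A[\fp^\infty]$ matters. Write $H$ for its homology, or for the value of its crystal on the extension.

In case (1), $\lambda$ is perfect on $H$ and $\iota\not\equiv\overline\iota$ modulo $v$. The orthogonal complement of $J_\Upsilon H$ is $J_{\Upsilon'}H$. The quotient $J_\Upsilon H/J_{\Upsilon'}H$ is the direct sum of its $\iota$-part and its $\overline\iota$-part, which are isotropic, of rank two, and dual to each other. An $\co_E$-stable Lagrangian satisfying (b) is therefore the same as a line in the $\iota$-part. Multiplication by a generator of $J_\Upsilon\otimes\Ov$ identifies that part with $H_\iota$, and this defines $\cF$. The same recipe turns $\Fil(A_0)$ into all of $H(A_0)_\iota$. Both assertions now follow from Grothendieck--Messing theory.

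In case (2), $x^\dagger$ is a homomorphism by (a), and $\alpha$ is a unit at $\fp$. The projector $\alpha^{-1}xx^\dagger$ gives an orthogonal decomposition
\begin{equation}\label{eq:split}
A[\fp^\infty]=A_0[\fp^\infty]\times G,
\end{equation}
and the same holds for any deformation of $(A,x)$. By (b), $\co_E$ acts on the line $J_\Upsilon H(G)/\Fil(G)$ through $\iota$. Hence $\Fil(G)$ contains $J_{\Phi_1}H(G)$, and equals it by comparing ranks. So (b) says exactly that $G$ has type $\Phi_1$. By Lemma \ref{lem:rigid}, the pair $(A,x)$ lifts uniquely.
\end{proof}

By (1), $\cX_{\Ov}$ is smooth of relative dimension one at a good place. The description in (1) also holds in characteristic zero, with the Gauss--Manin connection in place of the crystal. Thus $X$ is a smooth curve, $Z(\alpha)$ is \'etale over $K$, and the derivative of $\cF$ is an isomorphism
\begin{equation}\label{eq:KS}
T_PX\simeq\Hom(\cF,H(A)_\iota/\cF)=\cL_K .
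\end{equation}
The same is true at any point equipped with a quasi-isogeny to $P$.

\begin{lemma}\label{lem:proper}
Every point of $X$ over a discretely valued field has potentially good reduction. In particular $X$ is proper, and so is $\cX_{\Ov}$ at a good place.
\end{lemma}

\begin{proof}
The toric part of the semistable reduction carries an action of $\co_E$, so its dimension is $0$ or $2d$. In the second case $A$ is uniformized by a torus, and $\Lie(A)$ is obtained from its cocharacter group by extension of scalars. Every $\sigma$ would then occur once in $\Lie(A)$. But by (b) the elements of $\Upsilon$ occur twice, and $\Upsilon\neq\emptyset$ because $d\ge2$. Properness follows from the valuative criterion, since the generic fiber of a smooth stack is dense.
\end{proof}

\subsection{Complex uniformization}\label{ss:uniformization}

Let $v$ be archimedean, and let $A$ be a point of $X(K_v)$. The lattice
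\[
L=\Hom\big(H_1(A_0,\Z),H_1(A,\Z)\big)
\]
has signature $(1,1)$ at $w$, and is positive at the other real places. The Hodge structure of $A$ is determined by the line
\[
z=\Hom(H(A_0)_\iota,\cF)\subset\Hom(H(A_0)_\iota,H(A)_\iota)=L\otimes_{\co_E}K_v ,
\]
and the Riemann relations say that $z$ is positive. So the component of $X(K_v)$ through $A$ is the quotient of the disc $\mathcal D$ of positive lines by the unitary group of $L$. A vector $x\in L$ comes from a homomorphism $A_0\to A$ exactly when $x\in z$.

\subsection{A principal CM divisor}

Put $\Lambda_0=\widehat\co_E\oplus M$. Let $\mathcal T$ be the set of lattices $\Lambda\subset\widehat E\oplus\widehat W$ that equal $\Lambda_0$ away from $\fl$ and are self-dual at $\fl$. Each of them determines a point $P_\Lambda=A_\Lambda$ of $X(\overline K)$, with a quasi-isogeny to $A_0\times A_1$ under which $\Hom(\Ta A_0,\Ta A_\Lambda)=\Lambda$. A vector of unit norm splits off from a self-dual lattice, and $M_\fl$ is the only self-dual lattice in $\widehat W_\fl$. Therefore
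\begin{equation}\label{eq:primitive}
\Lambda_\fl\cap E_\fl\subset\fl\,\co_{E,\fl}\qquad\text{if }\Lambda\ne\Lambda_0 .
\end{equation}
In characteristic zero $\Hom(A_0,A_\Lambda)=\Lambda\cap E$. So for admissible $\alpha$, the divisor $Z(\alpha)$ contains no $P_\Lambda$ other than $P=P_{\Lambda_0}$.

Write $[P_\Lambda]$ for the divisor obtained by pushing forward along $P_\Lambda:\Spec(\overline K)\to X_{\overline K}$.

\begin{proposition}\label{prop:principal}
After enlarging $K$, there are a finitely supported function $n:\mathcal T\to\Z$ and a rational function $f$ on $X$ such that
\[
\mathrm{div}(f)=\sum_\Lambda n(\Lambda)[P_\Lambda],\qquad n(\Lambda_0)>0 .
\]
\end{proposition}

\begin{proof}
Call two self-dual lattices at $\fl$ \emph{neighbors} if their intersection has colength one in each. Sending an abelian variety to the sum of those whose $\fl$-adic Tate modules are its neighbors defines a Hecke correspondence $\mathsf T$ on the coarse curve of $X_{\overline K}$. It acts on the Picard group of this curve, which is an extension of a finitely generated group by an abelian variety. So there is a monic polynomial $\Pi$ with integer coefficients such that $\Pi(\mathsf T)$ kills the Picard group.

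Let $\mathsf T$ also denote the adjacency operator of the neighbor graph on $\mathcal T$, and let $\delta$ be the indicator function of the vertex $\Lambda_0$. Put
\[
n=\Pi(\mathsf T)^2\delta .
\]
The graph is locally finite. The component of $\Lambda_0$ is infinite, because $\Lambda_{0,\fl}$ is a hyperbolic plane. So there are vertices at distance $\deg\Pi$ from $\Lambda_0$, and $\Pi(\mathsf T)\delta$ is nonzero at them. Since $\mathsf T$ is symmetric, $n(\Lambda_0)=\|\Pi(\mathsf T)\delta\|_2^2>0$.

The divisor $\sum n(\Lambda)P_\Lambda=\Pi(\mathsf T)^2P$ on the coarse curve is principal. The generic automorphism group of $X$ is the group $\mu(E)$ of roots of unity, so $[P_\Lambda]$ is $\#\mu(E)$ times the pullback of the corresponding coarse point. We obtain $f$ by pulling back a function and raising it to this power.
\end{proof}

\section{The local reciprocity law}

In this section we compute the absolute values of $f(Z(\alpha))$, up to the coefficients of modular forms of weight two.

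\subsection{The statement}

Let $f^*(P)\in K^\times$ be the leading coefficient of $f$ at $P$, with respect to a local parameter $u$ such that $du(\ee)=1$ under \eqref{eq:KS}. At all other points put $f^*=f$. For admissible $\alpha$ define
\[
f(Z(\alpha))=\prod_{z\in Z(\alpha)(\overline K)}f^*(z)^{1/\#\Aut(z)}\in K^\times\otimes\Q .
\]
Let $\varphi=\sum_\Lambda n(\Lambda)1_\Lambda$, a Schwartz function on $\widehat E\oplus\widehat W$. For a nonzero $x=(a,x')\in E\oplus W_v$ put $x^\flat=(a,x'^\flat)$ and
\[
m_v(x)=\begin{cases}
g_w(Q(x'))&\text{if }x'\ne0,\\
-\log\|a\ee\|_v^2&\text{if $x'=0$ and $v$ is finite,}\\
-\log\|a\ee\|_v^2-\log(4\pi e^\gamma y_w)&\text{if $x'=0$ and $v$ is archimedean.}
\end{cases}
\]

\begin{theorem}\label{thm:local}
For admissible $\alpha$, define $b_v(\alpha,y)$ by
\begin{equation}\label{eq:local}
-\log|f(Z(\alpha))|_v^2=\sum_{\substack{x\in E\oplus W_v\\Q(x)=\alpha}}\varphi(x^\flat)\,m_v(x)+b_v(\alpha,y).
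\end{equation}
Then $\sum_{\alpha\text{ admissible}}b_v(\alpha,y)q^\alpha$ is modular of weight two for every $v$, and is zero for all but finitely many $v$.
\end{theorem}

By (M2), it is enough to show that the $b_v(\alpha,y)$ are the admissible coefficients of some modular form of weight two.

In the proof at $v$ we may enlarge $K$. We may also pull back to the finite \'etale cover of $\cX$ given by a full level $N$ structure, with $N\ge3$ prime to $v$, as this multiplies each term of \eqref{eq:local} by the degree of the cover. So for the rest of this section $\cX$ is a scheme, and
\[
\mathrm{div}(f)=\sum_jn_jP_j .
\]
Here $j$ runs over pairs consisting of a lattice $\Lambda_j$ in the support of $n$ and a level structure on $A_{\Lambda_j}$, and $n_j=n(\Lambda_j)$. Accordingly $\varphi$ becomes $\sum_jn_j1_{\Lambda_j}$. The points $P_j$ need not be distinct. At a point above $P$ the differential $du$ is well defined up to a root of unity, which does not affect absolute values.

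\subsection{Archimedean places}\label{ss:arch}

We work on one component $Y$ of $X(K_v)$, uniformized as in \S\ref{ss:uniformization}. For $x\in L$ and $z\in\mathcal D$, let $-R(x,z)\le 0$ be the hermitian norm of the projection of $x$ to $z^\perp$. Kudla's Green function is
\[
\Xi_\alpha(z)=\sum_{x\in L,\ Q(x)=\alpha}\Gamma\big(0,4\pi y_wR(x,z)\big).
\]
The sum converges because $\mathrm{Tr}_{F/\Q}Q+2R$ is positive definite. It descends to $Y$, and has a logarithmic singularity along $Z(\alpha)$.

Identify $\mathcal D$ with the unit disc, and put $\Omega=-dd^c\log(1-|z|^2)$, where $dd^c=\frac i{2\pi}\partial\overline\partial$. If $Q(x)=\alpha$, each of $R$ and $R+\alpha_w$ has the form $|\text{holomorphic}|^2/(1-|z|^2)$. Away from their zeros we thus have $dd^c\log R=dd^c\log(R+\alpha_w)=\Omega$. These two equations give
\[
dd^cR=(2R+\alpha_w)\Omega,\qquad dR\wedge d^cR=R(R+\alpha_w)\Omega,
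\]
and hence
\[
dd^c\,\Gamma(0,4\pi y_wR)=\big(4\pi y_w(R+\alpha_w)-1\big)e^{-4\pi y_wR}\,\Omega .
\]
So the smooth form $\Omega_\alpha$ that extends $dd^c\Xi_\alpha$ is the coefficient of $q^\alpha$ in
\begin{equation}\label{eq:KM}
-2i\,\frac{\partial}{\partial\tau_w}\Big(y_w\sum_{x\in L}e^{-4\pi y_wR(x,z)}q^{Q(x)}\Big)\cdot\Omega .
\end{equation}
The expression in parentheses is Siegel's theta function. It has weight zero at $w$ and weight two at the other real places, for a group independent of $z$. Therefore \eqref{eq:KM} is modular of weight two.

By Stokes' theorem $\int_Y\Omega_\alpha$ is the degree of $Z(\alpha)$ on $Y$. We record for later use that \emph{these degrees are coefficients of a modular form of weight two}.

At a point above $P$, let $\Xi_\alpha^*$ be the value of $\Xi_\alpha$ after its singular part, a multiple of $\log|u|^2$, has been removed. Elsewhere put $\Xi_\alpha^*=\Xi_\alpha$. Apply Green's formula to $\log|f|^2$ and $\Xi_\alpha$ on the complement of small discs around their singularities. On a circle $|u|=\epsilon$ around a common singularity the two terms in $\log\epsilon$ cancel. In the limit we get
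\[
-\sum_{z\in Z(\alpha)}\log|f^*(z)|_v^2=\sum_jn_j\,\Xi_\alpha^*(P_j)-\int_{X(K_v)}\log|f|_v^2\cdot\Omega_\alpha .
\]
By \eqref{eq:KM}, the integrals are coefficients of a modular form of weight two.

It remains to evaluate $\Xi_\alpha^*(P_j)$. At $P_j$ we have $L=\{x\in E\oplus W_v:x^\flat\in\Lambda_j\}$ and $R(x,P_j)=|Q(x')|_w$. A vector with $x'\ne0$ therefore contributes $m_v(x)$. Vectors $x=(a,0)$ of admissible norm occur only if $P_j$ lies above $P$. Near such a point the line $z$ is spanned by $(1,\ell)\in K_v\oplus\cL_{K_v}$, where $\ell=u\ee+O(u^2)$ by \eqref{eq:KS}. Then
\[
R(x,z)=\frac{\|a\ell\|_v^2}{1-\|\ell\|_v^2},
\]
so this vector contributes $-\log(4\pi e^\gamma y_w\|a\ee\|_v^2)=m_v(x)$. This proves Theorem \ref{thm:local} at $v$.

\subsection{Good places}

Let $v$ be good, with $w=\fp$. Then $\cX_{\Ov}$ is a smooth proper curve, and its completed local rings at closed points have the form $\Ov[[t]]$.

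Let $x:A_{0,k}\to A_k$ be a homomorphism of norm $\alpha$ at such a point, and let $I\subset\Ov[[t]]$ be the ideal of the locus to which it lifts. Let $\mathfrak m$ be the maximal ideal. By Proposition \ref{prop:deform}, the obstruction to lifting $x$ modulo $\mathfrak mI$ is a single element of $I/\mathfrak mI$. This element generates $I/\mathfrak mI$, so $I=(r_x)$ is principal by Nakayama's lemma. It is nonzero because $Z(\alpha)$ is finite. Thus $\cZ(\alpha)$ defines a Cartier divisor, with local equation $r=\prod_xr_x$.

For distinct points $z,z'$ of the geometric generic fiber, put $\langle z,z'\rangle=-\log|t(z)-t(z')|_v^2$ if they have the same reduction, and $\langle z,z'\rangle=0$ otherwise. For $z$ above $P$ put $\langle z,z\rangle=-\log|(dt/du)(z)|_v^2$. As before, a star denotes the leading coefficient in $u$ at points above $P$, and the value elsewhere. On a connected component $Y$ of $\cX_{\Ov}$, Weierstrass preparation gives
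\[
-\log|f^*(z)|_v^2=c_Y+\sum_jn_j\langle z,P_j\rangle,\qquad
-\log|r^*(P_j)|_v^2=c_Y'+\sum_{z\in Z(\alpha)}\langle z,P_j\rangle .
\]
The constants $c_Y$ and $c'_Y$ come from the multiplicities of the special fiber of $Y$, which is irreducible, in the two divisors. Since $\mathrm{div}(f)$ has degree zero on each $Y$, we obtain
\[
-\sum_{z\in Z(\alpha)}\log|f^*(z)|_v^2=-\sum_jn_j\log|r^*(P_j)|_v^2+\sum_Yc_Y\deg\big(Z(\alpha)|_Y\big).
\]
The last sum is a coefficient of a modular form of weight two, by \S\ref{ss:arch}. It vanishes unless $\mathrm{div}(f)$ has a vertical component at $v$, which happens for only finitely many $v$.

The homomorphisms at the reduction of $P_j$ are the $x=(a,x')\in E\oplus W_v$ such that $x^\flat\in\Lambda_j$ and $x'$ is integral at $\fp$. If $x'$ is not integral then $m_v(x)=0$, by Proposition \ref{prop:valuation}. So it remains to show that $-\log|r_x^*(P_j)|_v^2=m_v(x)$ for each such homomorphism.

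Suppose that $x'=0$, and choose $t$ to vanish at $P_j$. By Proposition \ref{prop:deform}, the line $\cF$ over $\Ov[t]/(t^2)$ is the graph of $t\ee_v$ for a generator $\ee_v$ of $\cL\otimes\Ov$, and $r_x$ is a unit times $at$ modulo $t^2$. Comparing with \eqref{eq:KS} gives $|dt/du|_v=\|\ee\|_v$. Hence $|r_x^*(P_j)|_v=\|a\ee\|_v$, as required.

Suppose that $x'\ne0$. Then $\fp$ is inert, and $p$ is odd and unramified in $E$. The element $r_x(P_j)$ cuts out the locus in $\mathrm{Spf}(\Ov)$ where $x'$ lifts to a map $A_0[\fp^\infty]\to A_1[\fp^\infty]$. The ideals $J_\Phi$ are now defined over the Witt ring of $k$, so by the proof of Lemma \ref{lem:rigid} both groups descend to that ring. The divided powers on $(p)$ are topologically nilpotent. By Grothendieck--Messing theory, $x'$ lifts modulo $p^m$ if and only if $x'_\iota\equiv0\pmod{p^m}$. Thus $|r_x(P_j)|_v=\|x'_\iota\|_v$, and Proposition \ref{prop:valuation} completes the proof at $v$.

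\subsection{Bad places}

Let $v$ be bad, with $w=\fp$, and let $\varpi$ be a uniformizer of $K_v$. All $\alpha$ below are admissible. By Lemma \ref{lem:proper}, $X(K_v)=\cX(\co_{K_v})$ is compact. By the same lemma and Proposition \ref{prop:deform}, $\cZ(\alpha)_{\Ov}$ is a finite disjoint union of copies of $\Spec(\Ov)$.

\begin{lemma}\label{lem:rational}
After a finite extension of $K$ that does not depend on $\alpha$, every geometric point of $Z(\alpha)$ maps into $X(K_v)$.
\end{lemma}

\begin{proof}
Extend $K$ so that a nonzero element of $W_v$ is defined over the residue field. Its realizations show that the characters through which the Galois group of $K_v$ acts on $\Ta A_0$ and $\Ta A_1$ agree away from $\fp$. These characters take values in $\widehat\co_E^\times$.

If $(A,x)$ is a geometric point of $Z(\alpha)$, then $A$ is isogenous to $A_0\times A_1$. So it corresponds to an $\widehat\co_E$-lattice in $(\Ta A_0\oplus\Ta A_1)\otimes\Q$. By \eqref{eq:split}, the $\fp$-part of the lattice is the sum of its intersections with the two factors. The lattice is therefore Galois stable, and $A$ has a model over $K_v$ with good reduction. Its polarization is a pair of $F$-multiples of $\lambda_0$ and $\lambda_1$, so it descends too. The level structure is defined over an unramified extension of bounded degree.
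\end{proof}

Let $U\subset X(K_v)$ be a congruence class modulo $\varpi^m$. Let $L_U$ be the lattice of homomorphisms $A_0\to A$ over $\Ov/\varpi^m$, where $A$ is any point of $U$. Because $\cZ(\alpha)(\Ov)=\cZ(\alpha)(\Ov/\varpi^m)$, Lemma \ref{lem:rational} gives a bijection
\begin{equation}\label{eq:count}
\{\text{points of $Z(\alpha)$ above $U$}\}\simeq\{x\in L_U:Q(x)=\alpha\}.
\end{equation}
If these sets are nonempty for some $\alpha$, then $A_k$ is isogenous to $A_{0,k}^2$. Homomorphisms lift up to isogeny along nilpotent thickenings, so $L_U$ is then totally positive of rank two. From (M3) and compactness we get the following.

\begin{lemma}\label{lem:theta}
If $\varepsilon$ is a locally constant function on $X(K_v)$, then the sums $\sum_{z\in Z(\alpha)}\varepsilon(z)$ are coefficients of a modular form of weight two. \qed
\end{lemma}

So only the singularities of $\log|f|_v$ matter. Let $U_j$ be the class of $P_j$ modulo $\varpi^m$, where $m$ is large and in particular $p\mid\varpi^m$. For $z\in U_j$ the abelian schemes at $z$ and $P_j$ agree modulo $p$, so crystalline homology identifies their de Rham homology. Near $P_j$ this identification is parallel transport for the Gauss--Manin connection. Indeed, a small closed disc around $P_j$ gives a map $\mathrm{Spf}(\Ov\langle t\rangle)\to\cX$ that is constant modulo $p$, and the crystal trivializes the homology together with its connection over this disc.

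For large $m$, the line $\cF_z$ thus becomes the graph of an element $\ell_j(z)\in\cL_{K_v}$. The map $\ell_j$ is analytic, it vanishes at $P_j$, and its derivative there is the isomorphism \eqref{eq:KS}. We may assume that it is injective on $U_j$. Then
\[
\varepsilon=-\log|f|_v^2+\sum_jn_j1_{U_j}\log\|\ell_j\|_v^2
\]
extends to a locally constant function on $X(K_v)$. Put $\ell_j^*(P_j)=\ee$, and $\ell_j^*=\ell_j$ elsewhere. By the definition of $f^*$, at each point $z$ of $Z(\alpha)$ we have
\[
-\log|f^*(z)|_v^2=\varepsilon(z)-\sum_jn_j1_{U_j}(z)\log\|\ell_j^*(z)\|_v^2 .
\]
By Lemma \ref{lem:theta}, it remains to show for each $j$ that the two sums
\begin{equation}\label{eq:two sums}
-\sum_{z\in Z(\alpha)\text{ above }U_j}\log\|\ell_j^*(z)\|_v^2
\qquad\text{and}\qquad
\sum_{\substack{Q(x)=\alpha\\x^\flat\in\Lambda_j}}m_v(x)
\end{equation}
differ by a coefficient of a modular form of weight two.

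Consider the lattice $L_j=L_{U_j}\subset E\oplus W_v$. Away from $\fp$ it equals $\Lambda_j$, by Lemma \ref{lem:rigid}. As $m$ grows, its $\fp$-part decreases to the set of homomorphisms of $\fp$-divisible groups that lift to $\Ov$. Such a homomorphism $(a,x')$ respects the Hodge filtrations, so $x'_\iota=0$, and $x'=0$ by Proposition \ref{prop:valuation}. The limit is therefore $\Lambda_{j,\fp}\cap E_\fp$. There are two cases.

Suppose that $\Lambda_{j,\fp}=\Lambda_{0,\fp}$. Then $L_{j,\fp}=\co_{E,\fp}\oplus L'$, and $L'$ is arbitrarily small for large $m$. Let $x=(a,x')\in L_j$ correspond to $z$ under \eqref{eq:count}. As $\alpha$ is a unit at $\fp$, so is $a$. Since $x$ lifts to $z$, we have $\cF_z=x(H(A_0)_\iota)$, that is,
\[
\ell_j(z)=x'_\iota/a .
\]
By Proposition \ref{prop:valuation}, $-\log\|\ell_j^*(z)\|_v^2=m_v(x)$, whether or not $x'$ is zero. The two sums in \eqref{eq:two sums} therefore differ by the terms with $x'\notin L'$. The function on $W_v\otimes_FF_\fp$ that is $0$ on $L'$ and $g_\fp\circ Q$ off $L'$ is locally constant. It has compact support because $Q$ is anisotropic at $\fp$. By (M3), these terms are the coefficients of a theta series of weight two.

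Suppose instead that $\Lambda_{j,\fp}\ne\Lambda_{0,\fp}$, so that $\fp=\fl$. By \eqref{eq:primitive} and compactness, $Q(L_j)\subset\fl$ for large $m$, and the first sum is empty. A nonzero term of the second sum has $\ord_\fl(a\overline a)>0$, again by \eqref{eq:primitive}. It also has $\ord_\fl Q(x')>0$, because for $x'\neq0$ the integer $\nu_\fl(Q(x'))$ is even and positive. This is impossible for admissible $\alpha$, so the second sum vanishes too.

This completes the proof of Theorem \ref{thm:local}. \qed

\section{Colmez's conjecture}

We now add up the local reciprocity laws to obtain Theorem \ref{thm:B}, and average over CM types to obtain Theorem \ref{thm:A}.

\subsection{The height of the tangent line}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Multiply \eqref{eq:local} by $\mu_v$ and sum over $v$. For fixed $\alpha$ only finitely many places contribute. The left side sums to zero by the product formula, and the terms with $x'=0$ are summed by \eqref{eq:height L}. We find that the admissible coefficients of
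\begin{multline}\label{eq:geometric}
\sum_{a\in E}q^{a\overline a}\Big[\varphi(a,0)\Big(2d\cdot h(\cL)-\sum_{w\mid\infty}\log(4\pi e^\gamma y_w)\Big)\\
+\sum_v\mu_v\sum_{0\ne x'\in W_v}\varphi(a,x'^\flat)\,g_w(Q(x'))\,q^{Q(x')}\Big]
\end{multline}
are those of a modular form of weight two.

Given $t\in\widehat E^1$, replace $A_1$ by the isogenous abelian variety with Tate module $t\cdot\Ta A_1$ and the induced polarization. This does not change $\fs_1$, $\fn$, $\widehat W$, $W_v$, the curve $X$, or the polynomial $\Pi$. By Lemma \ref{lem:eigenline} it does not change $h(\cL)$. It replaces $\varphi(a,x')$ by $\varphi(a,t^{-1}x')$. So the statement about \eqref{eq:geometric} remains true after averaging over $t\in[E^1]$, which is a finite average.

On the other hand, the series
\[
\sum_{a\in E}q^{a\overline a}\,\mathcal E\big(\varphi(a,\cdot)\big)
\]
is a finite sum of products of two forms of weight one, by (M3) and Proposition \ref{prop:eisenstein}. Subtract it from the average of \eqref{eq:geometric}. Everything cancels except the two constants. If $a\overline a$ is admissible, then $\varphi(a,0)=n(\Lambda_0)1_{\co_E}(a)$ by \eqref{eq:primitive}. Using (M2), we conclude that
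\[
\Big(2d\cdot h(\cL)+\log\N\fn-2\frac{L'(0,\chi)}{L(0,\chi)}\Big)\cdot n(\Lambda_0)\sum_{\substack{a\in\co_E\\a\overline a\text{ admissible}}}q^{a\overline a}
\]
is modular of weight two. The theta series here is nonzero and has weight one, and $n(\Lambda_0)>0$. By (M1) the first factor is zero. In view of \eqref{eq:height L}, this is Theorem \ref{thm:B}.
\end{proof}

\subsection{The average over CM types}

\begin{lemma}\label{lem:faltings}
We have
\[
\frac1{2^d}\sum_\Phi h^\Falt_{(E,\Phi)}=\frac14\log|D_F|-\frac1{2^d}\sum_\Phi\sum_{\sigma\in\Phi}h(\Phi,\sigma).
\]
\end{lemma}

\begin{proof}
For $\sigma\ne\sigma'$ let $\mathfrak a_{\sigma,\sigma'}\subset\co_K$ be the ideal generated by all $\sigma a-\sigma'a$ with $a\in\co_E$. Put $\Delta(\sigma,\sigma')=\log\N\mathfrak a_{\sigma,\sigma'}/[K:\Q]$. Let $(A,\lambda)$ have type $\Phi$. By \eqref{eq:monogenic} and Vandermonde's formula, the determinant of the injection
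\[
\Lie(A)=H(A)/J_\Phi H(A)\to\bigoplus_{\sigma\in\Phi}H(A)_\sigma
\]
generates the product of the $\mathfrak a_{\sigma,\sigma'}$ over unordered pairs in $\Phi$.

At a complex place choose bases $b_\sigma$ of the lines $H(A)_\sigma$ for $\sigma\in\Phi$, and let $s$ be the holomorphic form dual to their wedge product. Since $|\int_A\psi_B^d/d!|=\sqrt{\deg\lambda}$, we have $\|s\|^2\prod_\sigma\|b_\sigma\|^2=\sqrt{\N\fs}$. Together these facts give
\[
h^\Falt_{(E,\Phi)}=\sum_{\{\sigma,\sigma'\}\subset\Phi}\Delta(\sigma,\sigma')-\sum_{\sigma\in\Phi}h(\Phi,\sigma).
\]

By \eqref{eq:monogenic} again, $\prod_{\sigma'\ne\sigma}\mathfrak a_{\sigma,\sigma'}$ is generated by $\sigma(\fd_E)$, and $\mathfrak a_{\sigma,\overline\sigma}$ is generated by $\sigma(\fd_{E/F})$. Hence
\[
\sum_{\sigma'\ne\sigma,\overline\sigma}\Delta(\sigma,\sigma')=\frac1d\log|D_F| .
\]
The sum of $\Delta$ over all unordered pairs that are not complex conjugate is therefore $\log|D_F|$. Each such pair lies in a quarter of the CM types.
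\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Adding \eqref{eq:conjugate} for $(\Phi_0,\iota)$ to Theorem \ref{thm:B} gives
\[
h(\Phi_1,\iota)+h(\Phi_0,\overline\iota)=\frac1d\cdot\frac{L'(0,\chi)}{L(0,\chi)}+\log(2\pi)+\frac1{2d}\log|D_E| .
\]
The map $(\Phi_1,\iota)\mapsto(\Phi_0,\overline\iota)$ is an involution on the $2^dd$ pairs $(\Phi,\sigma)$ with $\sigma\in\Phi$. Summing over these pairs, we find
\[
\frac1{2^d}\sum_\Phi\sum_{\sigma\in\Phi}h(\Phi,\sigma)=\frac12\cdot\frac{L'(0,\chi)}{L(0,\chi)}+\frac d2\log(2\pi)+\frac14\log|D_E| .
\]
The theorem now follows from Lemma \ref{lem:faltings}.
\end{proof}

\end{document}
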